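# Entire quotients, roots and factorization of E-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every entire function algebraic over the ring of E-functions is an E-function. This settles Jossen's conjecture on entire quotients. We deduce the Ritt-type factorization of E-functions conjectured by Fischler and Rivoal, and show that coprime E-functions have $o(r)$ common zeros in $|z|\le r$. We also prove the conjecture that the units of the ring of values of E-functions are the numbers $\alpha e^\beta$ with $\alpha\ne0$ and $\beta$ algebraic.

## 1. Introduction

A function is *holonomic* if it satisfies a nonzero linear differential equation with polynomial coefficients. An *E-function* is a holonomic series $\sum a_nz^n/n!\in\overline{\mathbb Q}[[z]]$ such that, for some $C$, the conjugates of $a_n$ and a common denominator of $a_0,\dots,a_n$ are bounded by $C^{n+1}$. The series $\sum a_nz^n$ is then a *G-function*.

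E-functions form a ring $\mathcal E$ of entire functions of exponential type. Its units are the $\alpha e^{\beta z}$ with $\alpha\in\overline{\mathbb Q}^\times$ and $\beta\in\overline{\mathbb Q}$. Let $\mathbf E=\{f(1):f\in\mathcal E\}$ be the ring of their values at algebraic points.

In 2021 Jossen made the following conjecture (see [FR2, Conjecture 1.1]).

1. If $f,g\in\mathcal E$ and $f/g$ is entire, then $f/g\in\mathcal E$.
2. Two E-functions with a common zero have a non-unit common divisor in $\mathcal E$.

**Previous results.** For exponential sums, theorems on quotients, algebraic equations and factorization go back to Ritt [R]. Their extensions to polynomial coefficients are reviewed in [FR2]. Part 1 was known in three cases:

- $f$ and $g$ are exponential polynomials;
- $g$ is a polynomial (André [A1], Beukers [B]);
- $f=Lg$ for a differential operator $L$ over $\overline{\mathbb Q}(z)$ (Fischler and Rivoal [FR2, Theorem 1.2]).

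Fischler and Rivoal also extracted $m$-th roots of globally bounded E-functions in $\mathbb Q[[z]]$ whose zeros all have multiplicity $m$ and whose differential order is at most $m+1$ [FR2, Theorem 1.5]. They conjectured a factorization theorem for $\mathcal E$ [FR2, §5]. Recently they proved that $\mathbf E$ is not a field. They recorded a conjectural description of its units [FR3, Conjecture 1.2] and proved it for numbers of the form $\sum\alpha_je^{\beta_j}$.

**New results.**

**Theorem 1.** *An entire function that is algebraic over $\operatorname{Frac}\mathcal E$ is an E-function. In particular, part 1 of Jossen's conjecture holds, and every entire $m$-th root of an E-function is an E-function.*

Call an E-function *simple*, with *support* $\mathbb Q\beta$, if it equals $u\,z^{-\omega}P(e^{\beta z})$. Here $u$ is a unit, $\beta\in\overline{\mathbb Q}^\times$, the polynomial $P\in\overline{\mathbb Q}[X]$ is nonconstant with $P(0)\neq0$, and $\omega$ is the multiplicity of $1$ as a root of $P$.

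**Theorem 2.** *Every nonzero E-function is the product of a unit, finitely many irreducible E-functions, and finitely many simple E-functions with pairwise distinct supports. The factors are unique up to order and units. Irreducible E-functions are prime, and any two E-functions have a greatest common divisor.*

**Theorem 3.** *Two nonzero E-functions without a non-unit common divisor have $o(r)$ common zeros in $|z|\le r$.*

**Theorem 4.** *The units of $\mathbf E$ are exactly the numbers $\alpha e^\beta$ with $\alpha\in\overline{\mathbb Q}^\times$ and $\beta\in\overline{\mathbb Q}$.*

We do not prove part 2 of Jossen's conjecture. Theorem 3 gives its conclusion when the common zeros have positive upper density.

**Method.** As shown in [FR1], the Laplace transform identifies the solutions of an E-operator with the direct sum of the microsolution spaces of a G-operator at its singular points $\rho$. So, in a sector of opening greater than $\pi$, each solution splits into terms $e^{\rho z}\times(\text{a slowly varying function})$. We use this splitting multiplicatively, to embed rings of E-functions in group algebras where arguments in the style of Ritt apply. Differential Galois theory glues the sectors together, and a $p$-adic argument controls the denominators.

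The purely exponential form of the splitting is essential. The function $\sin(\pi z)/(\sqrt z\sin\pi\sqrt z)$, a variant of a classical example, is an entire quotient of holonomic entire functions of exponential type, yet it is not holonomic.

## 2. Preliminaries

Put $k=\overline{\mathbb Q}(z)$ and $\partial=d/dz$. We use the following known facts.

**(F1)** ([A1]; [FR1, Theorem 5 and §4.2].) Every E-function is annihilated by an E-operator. An E-operator is singular only at $0$ and $\infty$. It has a basis of solutions $(F_1,\dots,F_n)z^C$, with $F_i\in\mathcal E$ and $C$ a rational upper triangular matrix. Its Wronskian has the form $cz^be^{\beta z}$.

**(F2)** ([A1]; [FR1, §§3.3, 3.4, 4.1].) An E-operator has a formal basis at infinity whose members are $e^{\rho z}$, with $\rho\in\overline{\mathbb Q}$, times finite sums of terms $z^r(\log z)^j\mathfrak f(1/z)$, with $r\in\mathbb Q$. The power series $\mathfrak f$ are 1-summable in all but finitely many directions modulo $2\pi$. Summing in such a direction $\theta$ gives a basis of solutions in a sector of opening greater than $\pi$ bisected by $\theta$.

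**(F3)** ([B, Corollary 1.4 and Proposition 4.1].) A nonzero $f\in\mathcal E$ has finitely many algebraic zeros. If $\alpha$ is one of them, then $f/(z-\alpha)\in\mathcal E$.

**(F4)** ([PS, Chapter 1].) Consider a fundamental matrix lying in a differential field extension with no new constants. Its entries and inverse determinant generate the Picard–Vessiot ring. This ring has no nontrivial differential ideal, and its spectrum is a torsor under the differential Galois group. In particular it is smooth and has no nontrivial Galois-stable ideal. The Galois correspondence holds for its fraction field.

### 2.1. E-systems

An *E-system* is a direct sum $Y'=MY$ of companion systems of E-operators. It is an E-system *for* $f_1,\dots,f_s$ if each $f_i$ is annihilated by one of these operators.

By (F1), $M$ has entries in $\overline{\mathbb Q}[z^{\pm1}]$. There is a fundamental matrix $Y=Uz^C$, where $U$ has entries in $\mathcal E[1/z]$ and $\det U=cz^me^{\beta z}$. Put
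$$A_0=\overline{\mathbb Q}[z^{\pm1}][U,1/\det U]\subset\mathcal E[1/z],\qquad A=kA_0\subset k\mathcal E .$$
These are differential rings, since $U'=MU-UC/z$. Adding summands to the system enlarges them.

**Lemma 5.**

(a) *The rings $A_0$ form a directed family with union $\mathcal E[1/z]$.*

(b) *Every holonomic element of $\operatorname{Frac}\mathcal E$ lies in $k\mathcal E$.*

(c) *Every entire function in $k\mathcal E$ lies in $\mathcal E$.*

*Proof.* Let $0\neq f\in\mathcal E$. For an E-operator annihilating $f$, write $(f,f',\dots,f^{(n-1)})^T=Uz^Cv$ with $v$ constant. The entries of the nonzero vector
$$z^Cv=U^{-1}(f,\dots,f^{(n-1)})^T$$
lie in $\mathbb C[z^{\mathbb Q},\log z]\cap\overline{\mathbb Q}((z))=\overline{\mathbb Q}[z^{\pm1}]$. Hence $f\in A_0$, which gives (a). It also follows that $f$ and its derivatives generate the unit ideal of $k\mathcal E$. So $k\mathcal E$ has no nontrivial differential ideal.

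If $u\in\operatorname{Frac}\mathcal E$ is holonomic, then $\{a\in k\mathcal E: au^{(j)}\in k\mathcal E\text{ for all }j\}$ is a nonzero differential ideal. It therefore contains $1$, which gives (b). Part (c) follows from (F3). ∎

### 2.2. Large sectors

On the Riemann surface of the logarithm let $\Sigma=\{|\arg z-\theta|\le\pi/2+\delta\}$, where $0<\delta<\pi/2$. Let $\mathcal G$ be the ring of germs at infinity of functions that, on some slightly wider sector, are holomorphic with a Gevrey-1 expansion in $\mathbb C[[1/z]]$.

Watson's theorem says that a holomorphic function decaying exponentially in a sector of opening greater than $\pi$ vanishes. So nonzero elements of $\mathcal G$ have nonzero expansions. Consider the differential field
$$\mathcal K=\operatorname{Frac}\,\mathcal G[z^{\mathbb Q},\log z]\supset\mathbb C(z).$$
Grouping powers of $z$ modulo $\mathbb Z$ shows that each $a\in\mathcal K^\times$ is holomorphic for large $z\in\Sigma$ and satisfies, uniformly there,
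$$a(z)\sim cz^r(\log z)^j\qquad(c\ne0,\ r\in\mathbb Q,\ j\in\mathbb Z).\tag{1}$$

Given an E-system, let $V$ be the $\mathbb Q$-span of the numbers $\rho$ in (F2). Call $\theta$ *admissible* if summation in direction $\theta$ is possible and $\ell(\gamma)=\operatorname{Re}(\gamma e^{i\theta})$ is injective on $V$. All but countably many $\theta$ are admissible. For admissible $\theta$ and a fixed small $\delta$, the entries of $Y$ and $1/\det Y$ lie in
$$\Lambda=\sum_{\gamma\in V}\mathcal Ke^{\gamma z}.$$

For $b=\sum a_\gamma e^{\gamma z}$ with some $a_\gamma\ne0$, put $w(b)=\max\{\ell(\gamma):a_\gamma\ne0\}$. By (1),
$$\log|b(xe^{i\theta})|=w(b)x+O(\log x)\qquad(x\to+\infty).\tag{2}$$
So the sum defining $\Lambda$ is direct, and $\Lambda$ is the group algebra $\mathcal K[V]$. The function $w$ and formula (2) extend to $\operatorname{Frac}\Lambda$.

**Lemma 6** (Carlson–Watson). *Let $u$ be holomorphic and $O(e^{\tau|z|})$ for large $z\in\Sigma$, with $\tau\ge0$. If $u(xe^{i\theta})=O(e^{-\lambda x})$ and $\lambda\sin\delta\ge\tau+1$, then $u=0$.*

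*Proof.* After a rotation and a translation, $\theta=0$ and $u$ is holomorphic on the whole closed sector. The function $u(z)e^{(\lambda-i)z}$ is bounded on the rays of argument $0$ and $\pi/2+\delta$. By Phragmén–Lindelöf it is bounded between them. Arguing likewise below the real axis, we get $|u(x+iy)|\ll e^{-\lambda x-|y|}$ on $\Sigma$. Thus $u$ decays exponentially in a sector of opening greater than $\pi$. ∎

## 3. Holonomy

**Proposition 7.** *An entire function $h$ algebraic over $\operatorname{Frac}\mathcal E$ is holonomic.*

*Proof.* Let $f_0h^d+\dots+f_d=0$ with $f_i\in\mathcal E$ and $f_0\ne0$. The function $f_0h$ is integral over $\mathcal E$, so it has exponential type. By Lindelöf's theorem on entire quotients, so does $h$. Fix $\tau$ larger than the type of $h$.

Take an E-system for the $f_i$. Let $R=\mathbb C(z)[Y,1/\det Y]$, let $L=\operatorname{Frac}R$, and let $G$ be the Galois group of $L/\mathbb C(z)$. Then $h$ is algebraic over $L$.

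**Step 1: in each admissible direction, $h$ has a finite exponential expansion.**

Let $\mathcal N$ be the field of formal sums $\sum_{\gamma\in V}c_\gamma e^{\gamma z}$, with $c_\gamma\in\overline{\mathcal K}$, having for each $\lambda$ only finitely many nonzero terms with $\ell(\gamma)\ge-\lambda$. It is complete for the valuation $-w$. Its value group is divisible, and its residue field is algebraically closed of characteristic zero. Hence $\mathcal N$ is algebraically closed.

With termwise differentiation, $\mathcal N$ is a differential extension of $F=\operatorname{Frac}\Lambda$. Its constants are $\mathbb C$. Indeed, suppose $c'=-\gamma c$ with $c\in\overline{\mathcal K}^\times$. The norm of $c$ is then an element of $\mathcal K^\times$ proportional to $e^{-n\gamma z}$ for some $n\geq1$, and (1) forces $\gamma=0$.

Let $h_1,\dots,h_m\in\mathcal N$ be the conjugates of $h$ over $F$. The corresponding embeddings of $F(h)$ commute with $\partial$. Fix $\lambda\ge(\tau+1)/\sin\delta$. The $h_i$ have finitely many terms $ce^{\gamma z}$ with $\ell(\gamma)\ge-\lambda$. Each lies in the $\partial$-stable space $\mathcal K(c)e^{\gamma z}$, which has finite dimension over $\mathcal K$. So some nonzero $P\in\mathcal K[\partial]$ annihilates all these terms.

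The function $u=Ph$ is a root of $\prod_i(X-Ph_i)=X^m+b_1X^{m-1}+\dots+b_m$. Here $b_j\in F$, and $w(b_j)<-j\lambda$ whenever $b_j\neq0$. By (2),
$$|u(xe^{i\theta})|\le2\max_j|b_j(xe^{i\theta})|^{1/j}=O(e^{-\lambda x}).$$
By (1) and Cauchy's estimates, $u=O(e^{\tau|z|})$ on $\Sigma$. Lemma 6 gives $Ph=0$, so $Ph_1=0$. Since $P$ acts termwise, each term of $h_1$ is a solution of $P$. These terms are linearly independent over $\mathbb C$, so there are finitely many.

**Step 2: a dense subgroup of $G$.** This is a case of Ramis's density theorem, which we prove directly.

For admissible $\theta$, the divisible group $\mathbb T_\theta=\operatorname{Hom}(V,\mathbb C^\times)$ acts on $\mathcal N$ by the differential automorphisms
$$\sigma\Big(\sum c_\gamma e^{\gamma z}\Big)=\sum\sigma(\gamma)c_\gamma e^{\gamma z}.$$
These fix $\mathbb C(z)$ and send $Y$ to fundamental matrices, so they induce elements of $G$. Let $\mu\in G$ be the monodromy around $0$.

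Suppose $u\in L$ is fixed by $\mu$ and by every $\mathbb T_\theta$. Then $u$ is single-valued and meromorphic on $\mathbb C^\times$. Near $0$ it is a monodromy-invariant element of $\mathbb C(\{z\})(z^{1/\nu},\log z)$ for some $\nu$, so it is meromorphic at $0$. In each admissible direction it lies in $\mathcal K$, so by (1) it is meromorphic at $\infty$. Thus $u\in\mathbb C(z)$. By the Galois correspondence, $\mu$ and the $\mathbb T_\theta$ generate a Zariski dense subgroup of $G$.

**Step 3: all derivatives of $h$ are integral over $R$.**

For $y$ algebraic over $L$, let $Z(y)$ be the set of height-one primes $\mathfrak p$ of $R$ such that some $y^{(n)}$, $n\geq 0$, is not integral over $R_{\mathfrak p}$. This set depends only on the minimal polynomial of $y$ over $L$.

It is finite. To see this, choose $0\neq b\in R$ so that the minimal polynomial has coefficients in $R[1/b]$ and invertible discriminant there. Then $R[1/b][y]$ is integral over $R[1/b]$ and stable under $\partial$, so every prime of $Z(y)$ contains $b$.

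Put $Z=Z(h)=Z(h_1)$. Since $h$ is single-valued, $\mu Z=Z$. For $\sigma\in\mathbb T_\theta$ we have $\sigma Z=Z(\sigma h_1)$. By Step 1, the elements $\sigma h_1$ span a finite-dimensional $\mathbb C$-space, say with basis $\sigma_1h_1,\dots,\sigma_sh_1$. Hence
$$\sigma Z\subset\sigma_1Z\cup\dots\cup\sigma_sZ\qquad\text{for all }\sigma\in\mathbb T_\theta.$$
Each prime in $Z$ therefore has a finite orbit. As $\mathbb T_\theta$ is divisible, it fixes each of these primes.

By Step 2, the nonzero ideal $\bigcap_{\mathfrak p\in Z}\mathfrak p$ is $G$-stable. By (F4), $Z$ is empty. Since $R$ is normal, every $h^{(n)}$ is integral over $R$.

**Step 4: conclusion.**

Let $\kappa$ be the algebraic closure of $\mathbb C(z)$ in an algebraic closure of $L(h)$. Then $S=\kappa R$ is a Picard–Vessiot ring over $\kappa$. Since $\kappa$ is algebraically closed, $S\simeq\kappa\otimes\mathbb C[H]$, where the connected Galois group $H$ acts by right translations.

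By Step 3, the differential domain $B=S[h,h',\dots]\subset(\operatorname{Frac}S)(h)$ is finite over $S$. The module $\Omega_{B/S}$ is a finitely generated torsion $S$-module. The derivation acts on it by $a\,db\mapsto a'\,db+a\,d(b')$. Its annihilator is thus a nonzero differential ideal of $S$, so $\Omega_{B/S}=0$. Since $S$ is normal, $B$ is étale over $S$ [SGA1, I.9.5].

Every connected finite étale cover of $H_\kappa$ is dominated by the base change of an isogeny $\widetilde H\to H$ of connected complex groups ([SGA1, XIII.4.6]; [BS, Proposition 1.1]). So $B\subset\kappa\otimes\mathbb C[\widetilde H]$.

On $S$ write $\partial=\partial_\kappa\otimes1+\xi$. The derivation $\xi$ is $\kappa$-linear and commutes with right translations, so it is an invariant vector field. It lifts to an invariant vector field $\widetilde\xi$ on $\widetilde H_\kappa$. Derivations extend uniquely to algebraic extensions, so $\partial_\kappa\otimes1+\widetilde\xi$ agrees with $\partial$ on $B$.

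The Lie algebra of $\widetilde H$ acts locally finitely on $\mathbb C[\widetilde H]$. Hence $h$ satisfies a linear differential equation over $\kappa$. Its coefficients lie in a finite extension of $\mathbb C(z)$, so the derivatives of $h$ span a finite-dimensional $\mathbb C(z)$-space. ∎

Proposition 7 and Lemma 5(b),(c) already prove part 1 of Jossen's conjecture.

## 4. Proof of Theorem 1

For a finite place $v\mid p$ of a number field $K$, normalize $|p|_v=1/p$. "Almost all" means all but finitely many.

### 4.1. Two $p$-adic lemmas

For a system of rank $m$ over $K(z)$, let $r_v\le1$ be the radius of convergence of its solutions at the generic point, truncated at $1$. It is unchanged by rational gauge transformations and by duality. We use two results from [DGS].

- For the minimal equation of a G-function, $\sum_v\log(1/r_v)<\infty$, and $0$ is regular singular with rational exponents (Chudnovsky, Bombieri–André, Katz; Chapters VIII, VII, III).
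- Write $Y^{(j)}/j!=G_jY$. For almost all $v$, the Gauss norms satisfy $|G_j|_v\le j^{m-1}r_v^{-j}$ for all $j\ge1$ (Dwork–Robba; §IV.3).

The next bound is of Christol–Dwork type. We include a direct proof.

**Lemma 8.** *Let $y=\sum a_nz^n\in K[[z]]$ be a G-function. There are $c_1,c_2>0$ and $\varepsilon_v\ge0$ with $\sum\varepsilon_v<\infty$ such that, for almost all $v$ and all $n$:*

(a) $|a_n|_v\le(n+2)^{c_1}e^{\varepsilon_vn}$;

(b) $|a_n|_v\le1$ *if* $p>c_2(n+1)$.

*Proof.* The $a_n$ satisfy a polynomial recurrence whose leading coefficient is the indicial polynomial at $0$. This polynomial has rational roots, which gives (b).

For (a), replace $y(z)$ by $y(z^\nu)$ so that the exponents at $0$ are integers. Shearing turns the companion system into one of the form $zY'=M(z)Y$, with $M$ regular at $0$ and $M(0)$ nilpotent. Its dual has a fundamental matrix $Wz^J$, where $W\in GL_m(K[[z]])$, $W(0)=I$ and $J^m=0$. The function $y$ is a $K(z)$-linear combination of entries of $W^{-1}$.

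For $n\geq1$ put $P(X)=\prod_{i=1}^n(1-X/i)^m$. This polynomial is integer-valued, so $P(z\partial)$ is a $\mathbb Z$-linear combination of the operators $z^j\partial^j/j!$ with $j\le mn$. Consequently
$$P(z\partial)(Wz^J)=D_nWz^J,\qquad|D_n|_v\le(mn)^{m-1}r_v^{-mn},$$
where $D_n$ is a rational matrix whose poles are among those of $M$. For almost all $v$, none of these poles lies in the open unit disc. The Taylor coefficients of $D_n$ then obey the same bound.

Since $P(j+J)=0$ for $1\le j\le n$, we have $D_nW\equiv P(J)\pmod{z^{n+1}}$. That is,
$$W^{-1}\equiv P(J)^{-1}D_n\pmod{z^{n+1}}.$$
If $J$ is $v$-integral, then $|P(J)^{-1}|_v\le n^{m-1}$. So the coefficients of $W^{-1}$ up to order $n$ are bounded by $(mn)^{2m}r_v^{-mn}$. For almost all $v$, passing to the original series only replaces $n$ by $\nu n+O(1)$, and $r_v\ge1/2$. This gives (a) with $\varepsilon_v=\nu m\log(1/r_v)$. ∎

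The second lemma is a variant of a result of Dwork and Robba [DR]. Let $\mathcal T=\mathbb C_p\langle t\rangle$ be the Tate algebra with its Gauss norm.

**Lemma 9.** *Let $\eta\in\mathbb C_p[[t]]$ be a root of a monic polynomial of degree $d<p$ whose coefficients lie in $\mathcal T$ and have norm at most $1$. If all derivatives of $\eta$ are integral over $\mathcal T$, then all Taylor coefficients of $\eta$ have absolute value at most $1$.*

*Proof.* Let $F$ be the completion of $\operatorname{Frac}\mathcal T$, with valuation ring $O$. Let $\widetilde\eta\in\overline F$ be any conjugate of $\eta$ over $\operatorname{Frac}\mathcal T$. Let $O'$ be the valuation ring of $F(\widetilde\eta)$, so that $\widetilde\eta\in O'$.

The extension $F(\widetilde\eta)/F$ has degree less than $p$, so it has no defect and its residue extension is separable. The value group of $F$ is divisible, so the extension is unramified. Thus $O'=O[\zeta]$, where $\zeta$ is a root of a monic $g\in O[X]$ and $g_X(\zeta)$ is a unit.

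The Taylor homomorphism $a\mapsto\sum a^{(n)}x^n/n!$ maps $O$ into $O[[x]]$. This is clear for polynomials, and follows in general by taking quotients and limits. The image of $\zeta$ is the unique root of the transformed polynomial with constant term $\zeta$. By Hensel's lemma it lies in $O'[[x]]$. Hence $\widetilde\eta^{(n)}/n!\in O'$ for all $n$.

So all conjugates of $\eta^{(n)}/n!$ have absolute value at most $1$. Its minimal polynomial has coefficients in the normal ring $\mathcal T$, and they have norm at most $1$. Evaluating at $t=0$ gives $|\eta^{(n)}(0)/n!|\le1$. ∎

### 4.2. Reduction

Let $h$ be entire and of degree $d$ over $\operatorname{Frac}\mathcal E$. The Puiseux field over $\overline{\mathbb Q}$ is algebraically closed, so $h=\sum b_nz^n/n!$ has algebraic coefficients. By Proposition 7 it is holonomic.

The conjugates of each $h^{(n)}$ are holonomic, hence so are the coefficients of its minimal polynomial. By Lemma 5(b), these coefficients lie in $k\mathcal E$. By Lemma 5(c), we may multiply $h$ by a nonzero polynomial. So assume that its minimal polynomial is
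$$Q=X^d+f_1X^{d-1}+\dots+f_d\in\mathcal E[X].$$

Let $\mathcal D\in k[\partial]$ be the minimal operator of $h$. Using $\mathcal D$ to express the higher derivatives, we find further E-functions $f_{d+1},\dots,f_s$ and a nonzero polynomial $q$ such that
$$\text{every }h^{(n)}\text{ is integral over }K[z,1/q,f_1,\dots,f_s].\tag{3}$$
Here $K$ is a number field containing the coefficients of $h$, $q$ and the $f_i$.

At every place of $K$, the series $h$ has a positive radius of convergence. This is because a formal series algebraic over the convergent series converges.

### 4.3. Archimedean places

Take an E-system for $f_1,\dots,f_d$, with Picard–Vessiot field $L$ over $\mathbb C(z)$. Adjoin all solutions of $\mathcal D$, as germs at a base point. This gives a Picard–Vessiot field $L'$ with group $G'$ and monodromy subgroup $\Pi$.

By minimality, $G'h$ spans the solutions of $\mathcal D$. These are therefore algebraic over $L$. So $\Delta=\operatorname{Gal}(L'/L)$ is a finite normal subgroup, and it commutes with the identity component $G'^\circ$. Single-valued algebraic functions are rational, so $G'=G'^\circ\Pi$. Since $\Pi$ fixes $h$, we get $G'h=G'^\circ h$. It follows that $\Pi\cap\Delta$ fixes every solution of $\mathcal D$.

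The local monodromy at any $\alpha\in\mathbb C^\times$ lies in $\Pi\cap\Delta$. Moreover, each $gh$ with $g\in G'$ is bounded near $\alpha$, since it is a root of a monic polynomial whose coefficients solve E-operators. Thus $\mathcal D$ has a basis of solutions in $\mathbb C[[z-\alpha]]$ for every $\alpha\ne0$.

This property passes to $\mathcal D^\sigma$ for every $\sigma\in\operatorname{Aut}\mathbb C$. A point with a full basis of formal power series solutions is at worst regular singular, so these series converge. The germ $h^\sigma$ at $0$ therefore extends to an entire function. It satisfies $|h^\sigma|\le2\max_{i\le d}|f_i^\sigma|^{1/i}$, so it has exponential type. Cauchy's estimates give $|\sigma(b_n)|\le C^{n+1}$, as required.

### 4.4. Denominators

It remains to show that
$$\sum_{v\text{ finite}}\ \max_{n\le N}\log^+|b_n|_v=O(N).\tag{4}$$
Each single place contributes $O(N)$, so we may discard a fixed finite set of places.

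**Large primes.** Write $h=\sum h_nz^n$ and $Q_X(h)=cz^l+\cdots$ with $c\ne0$. For $n>l$, the number $-ch_n$ is the coefficient of $z^{n+l}$ in $Q(\sum_{j<n}h_jz^j)$. By Lemma 8(b) and induction, there is a constant $c_3$ such that $h_0,\dots,h_N$ are $v$-integral when $p>c_3N$. These places contribute nothing.

**The remaining primes.** We may assume that $p>d$, that the nonzero roots of $q$ are $v$-adic units, and that Lemma 8(a) holds for the G-functions attached to $f_1,\dots,f_s$ with common $c_1$ and $\varepsilon_v$. Put $\pi_p=p^{-1/(p-1)}$, so that
$$\pi_p^n\le|n!|_v\le pn\,\pi_p^n\qquad(n\ge1).$$
Choose $a\in\mathbb C_p$ with $\pi_pe^{-\varepsilon_v-2/N}\le|a|\le\pi_pe^{-\varepsilon_v-1/N}$, and substitute $z=at^{d!}$. Each $f_i$ becomes an element of $\mathcal T$ of norm at most
$$\sup_n\,(n+2)^{c_1}e^{-n/N}\le c_4N^{c_1},$$
where $c_4\geq1$ is independent of $v$ and $N$. The polynomial $q$ becomes a power of $t$ times a unit of $\mathcal T$.

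Let $\eta=h(at^{d!})$. By (3), its derivatives are integral over $\mathcal T[1/t]$. By Puiseux's theorem $Q$ splits over $\mathbb C_p[[t]]$, so the conjugates of these derivatives lie in $\mathbb C_p[[t]]$. Since $\mathcal T[1/t]\cap\mathbb C_p[[t]]=\mathcal T$, the derivatives are integral over $\mathcal T$.

Apply Lemma 9 to $\eta$ divided by a constant of absolute value between $c_4N^{c_1}$ and $2c_4N^{c_1}$. We get $|b_n/n!|_v|a|^n\le2c_4N^{c_1}$. Hence
$$\max_{n\le N}\log^+|b_n|_v\le N\varepsilon_v+\log p+O(\log N),$$
uniformly in $v$. There are $O(N/\log N)$ places with $p\le c_3N$, and $\sum\varepsilon_v<\infty$. This proves (4) and Theorem 1. ∎

## 5. The rings $A$, and the units of $\mathbf E$

Fix an E-system. Choose $\nu$ such that $\nu C$ has integer diagonal, and put
$$t=z^{1/\nu},\qquad k_1=\overline{\mathbb Q}(t),\qquad\widehat Y=Y\oplus\begin{pmatrix}1&\log z\\0&1\end{pmatrix}.$$
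The ring $\widehat A=A[t,\log z]=k_1[\widehat Y,1/\det\widehat Y]$ is a Picard–Vessiot ring over $k_1$. It is free over $A$, with basis $t^i(\log z)^j$ for $0\le i<\nu$ and $j\geq0$.

Elements of $\operatorname{Frac}A[t]$ are meromorphic functions of $t\in\mathbb C$, and $\log z$ is transcendental over them. So $k_1$ is algebraically closed in $\operatorname{Frac}\widehat A$. The Galois group $H$ is therefore connected, and it does not depend on $\nu$. By the theorems of Tsen and Steinberg, torsors under connected linear groups over $k_1$ are trivial. Thus
$$\widehat A\simeq k_1\otimes\overline{\mathbb Q}[H].\tag{5}$$

Let $\Gamma=\{\beta\in\overline{\mathbb Q}:e^{\beta z}\in A\}$. For $\beta\in\Gamma$, the group $H$ acts on $e^{\beta z}$ through a character $\chi_\beta$.

**Lemma 10.** *The map $\beta\mapsto\chi_\beta$ is an isomorphism from $\Gamma$ onto the character group of $H$.*

*Proof.* It is injective because $e^{\beta z}\notin k_1$ for $\beta\ne0$.

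By (5), a character defines a unit $u$ of $\widehat A$, hence of $A[t]$, with $u'/u\in k_1$. As $u$ is meromorphic in $t$, it equals $r(t)\exp P(t)$ with $r$ rational and $P$ a polynomial. It is also a unit of the group algebra $\Lambda$, so it lies in $\mathcal Ke^{\beta z}$ for some $\beta\in V$. By (1), $P(t)-\beta t^\nu$ is constant. The Laurent coefficients of $u$ are algebraic, so $u\in k_1^\times e^{\beta z}$. Finally $e^{\beta z}\in\widehat A\cap\overline{\mathbb Q}((z))=A$. ∎

**Proof of Theorem 4.** We specialize the torsor, in the spirit of André [A2]. The numbers $\alpha e^\beta$ are clearly units. Conversely, suppose $f(1)g(1)=1$ with $f,g\in\mathcal E$, and take an E-system for $f$ and $g$. The ring
$$\widehat A_0=A_0[t,\log z]=\overline{\mathbb Q}[t^{\pm1}][\widehat Y,1/\det\widehat Y]$$
defines an irreducible closed subvariety $\mathcal X\subset\mathbb G_m\times GL_{n+2}$, where $n$ is the size of $Y$. It has dimension $1+\dim H$ and is stable under right multiplication by $H$.

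Evaluation at $1$ on $A_0$ extends to a homomorphism $\widehat A_0\to\mathbf E[X]$ with $t\mapsto1$ and $\log z\mapsto X$. Let $D$ be its image.

For large $m$, the entries of $z^mU$ are E-functions satisfying a linear system with no pole at $1$. The Siegel–Shidlovskii theorem (see [B]) says that the transcendence degree of their values at $1$ equals their transcendence degree over $k$. Hence $\dim D=\dim H$.

The fibre of $\mathcal X$ at $t=1$ has dimension at most $\dim H$, so $\operatorname{Spec}D$ is one of its irreducible components. This component is stable under the connected group $H$. Comparing dimensions, it is a single coset of $H$.

By Rosenlicht's theorem [Ro], a unit on a connected algebraic group is a constant times a character. By Lemma 10, the unit $f(1)\in D$ is therefore a $\overline{\mathbb Q}^\times$-multiple of some $\chi_\beta$, viewed as a function on this coset.

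The set $\{q\in\overline{\mathbb Q}[z^{\pm1}]:qe^{\beta z}\in A_0\}$ is a nonzero differential ideal, so $e^{\beta z}\in A_0$. Its image $e^\beta\in D$ is also a nonzero multiple of $\chi_\beta$. Therefore $f(1)\in\overline{\mathbb Q}^\times e^\beta$. ∎

## 6. Factorization

We write $A',H',\Gamma'$ for the objects attached to a larger E-system.

**Lemma 11.** *The ring $A$ is regular and its Picard group is torsion. Every map $A\to A'$ is smooth and faithfully flat. There is a constant $c(A)$, independent of $A'$, such that*
$$\operatorname{Spec}A'\to\operatorname{Spec}\big(A\otimes_{\overline{\mathbb Q}[\Gamma]}\overline{\mathbb Q}[\Gamma']\big)\tag{6}$$
*is flat and its fibres have at most $c(A)$ irreducible components.*

*Proof.* Regularity descends from $\widehat A$. A connected linear group over an algebraically closed field has finite Picard group [FI]. So, by (5), some power of any invertible $A$-module becomes trivial over $(A\otimes_kk_2)[\log z]$ for a finite extension $k_2/k_1$. Setting $\log z=0$ and taking the norm shows that the module has finite order.

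Use the same $\nu$ for both systems, and trivialize both torsors by a $k_1$-point of $\operatorname{Spec}\widehat{A'}$. After the faithfully flat base change $A\to\widehat A$, the map $\operatorname{Spec}A'\to\operatorname{Spec}A$ becomes the surjection $H'\to H$ over $k_1$. This gives the second assertion.

Let $T$ and $T'$ be the largest torus quotients of $H$ and $H'$. The kernels $H_1$ and $H_1'$ are connected, each being generated by the derived group and the unipotent radical. The map $H_1'\to H_1$ is onto. The group $\pi_1(H_1(\mathbb C))$ is finite, since $H_1$ is an extension of a semisimple group by a unipotent one.

By Lemma 10, the same base change turns (6) into $H'\to H\times_TT'$. This homomorphism is surjective. Its kernel is $\ker(H_1'\to H_1)$, which has at most $c(A)=|\pi_1(H_1(\mathbb C))|$ components. ∎

**Lemma 12.** *For each height-one prime $\mathfrak p$ of $A$ there is a non-unit $\varpi_{\mathfrak p}\in\mathcal E$, without algebraic zeros, such that $\mathfrak pA'=\varpi_{\mathfrak p}A'$ for all sufficiently large $A'$.*

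*Proof.* Write $\mathfrak p^m=fA$. By (F3), we can take $f\in\mathcal E$ without algebraic zeros. For transcendental $\xi\in\mathbb C$, the localization of $A$ at $\{a:a(\xi)=0\}$ consists of germs holomorphic at $\xi$. The ideal $\mathfrak p$ is principal there, so $m$ divides $\operatorname{ord}_\xi f$.

Thus $f=\varpi^m$ with $\varpi$ entire, and $\varpi\in\mathcal E$ by Theorem 1. If $\varpi\in A'$, the invertible ideals $\mathfrak pA'$ and $\varpi A'$ have the same $m$-th power, so they are equal. By faithful flatness, $\varpi$ is not a unit. ∎

By Lemma 5(c), an E-function without algebraic zeros divides another E-function in $k\mathcal E$ if and only if it does so in $\mathcal E$. We use this below.

**Lemma 13.** *Either $\mathfrak p=(e^{\beta z}-c)A$ with $\beta,c\in\overline{\mathbb Q}^\times$, or $\mathfrak p\,k\mathcal E$ is generated by a finite product of prime elements of $\mathcal E$ without algebraic zeros.*

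*Proof.* Suppose $\mathfrak p$ contains some $e^{\beta z}-c$ with $0\ne\beta\in\Gamma$ and $c\in\overline{\mathbb Q}^\times$. After factoring this binomial, we may assume that $\beta$ is primitive in the lattice $\Gamma$. Then $\ker\chi_\beta$ is connected. By (5), the binomial generates a prime ideal of $\widehat A$, hence of $A$. This prime equals $\mathfrak p$.

Otherwise $\Gamma$ injects into $F^\times/\overline{\mathbb Q}^\times$, where $F=\operatorname{Frac}(A/\mathfrak p)$. This group is free abelian, because it embeds in the divisor group of a normal projective model of $F$. So $\Gamma$ has finite index $n_0$ in its saturation there.

Write $\Gamma'=\Gamma''\oplus\mathbb Z^r$ with $\Gamma''=\Gamma'\cap\mathbb Q\Gamma$. By Kummer theory, $F\otimes_{\overline{\mathbb Q}[\Gamma]}\overline{\mathbb Q}[\Gamma'']$ is a product of $[\Gamma_1:\Gamma]$ fields, where $\Gamma_1$ consists of the elements of $\Gamma''$ whose image in a chosen factor lies in $F$. The torsion-free group $\Gamma_1$ embeds in the saturation of $\Gamma$, so $[\Gamma_1:\Gamma]\le n_0$.

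Hence $F\otimes_{\overline{\mathbb Q}[\Gamma]}\overline{\mathbb Q}[\Gamma']$ has at most $n_0$ minimal primes. By Lemma 11, $\mathfrak pA'$ is a product of at most $c(A)n_0$ distinct height-one primes.

Choose $A'$ to maximize their number. Each of these primes $\mathfrak q$ then stays prime in every larger ring of the family. So $\varpi_{\mathfrak q}$ is prime in $k\mathcal E$, and therefore in $\mathcal E$. ∎

**Proof of Theorem 2.** Simple functions have no algebraic zeros, by Hermite–Lindemann. Two simple functions with distinct supports have no common zero, by Gelfond–Schneider.

*Existence.* Given $0\ne f\in\mathcal E$, choose $A$ containing $f$ and factor $fA$ into height-one primes. By Lemma 13, $f$ is a unit of $k\mathcal E$ times a product of simple functions and of primes without algebraic zeros. By Hadamard's factorization theorem, that unit is $r(z)e^{\beta z}$ with $r\in k$ and $\beta\in\overline{\mathbb Q}$. The other factors have no algebraic zeros, so $r$ is a polynomial. Its factors $z-\alpha$ are prime by (F3). Multiplying together the simple factors with equal support gives the factorization.

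Simple functions are reducible, as one sees by writing them in terms of $e^{\beta z/2}$. So every irreducible E-function is prime.

*Uniqueness.* Suppose a prime $\varpi$ divides a simple function. Then for every $n$ it divides some $e^{\beta z/n}-c_n$, with $\beta$ fixed. So its zeros are simple, and their differences lie in $(2\pi in/\beta)\mathbb Z$ for all $n$. Thus $\varpi$ has exactly one zero. Then $\varpi'/\varpi\in\mathbb C(z)\cap\overline{\mathbb Q}((z))=k$, so this zero is algebraic, a contradiction.

The prime factors of two factorizations can therefore be matched and cancelled. What remains determines the zero divisor of the simple factor of each support. It hence determines that factor up to a unit.

*Greatest common divisors.* By uniqueness, we may treat each prime and each support separately. For a prime, take the smaller exponent. For two simple functions with the same support, write both in terms of one exponential $e^{\beta z}$ and take the gcd of the two polynomials. The resulting simple function, or unit, has as zero divisor the minimum of the two zero divisors. By Theorem 1 it is their gcd in $\mathcal E$. ∎

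## 7. Common zeros: proof of Theorem 3

Let $f,g$ be nonzero and coprime in $\mathcal E$, and take an E-system for them. By Lemma 12, no height-one prime of $A$ contains both.

By (1), at a large zero of $f$ in an admissible sector, two distinct exponents of $f$ satisfy $\operatorname{Re}((\gamma-\gamma')z)=O(\log|z|)$. So the large zeros lie within distance $O(\log|z|)$ of finitely many rays. Fix one such ray $\arg z=\varphi$, an admissible $\theta$ with $|\theta-\varphi|<\pi/4$, and $\varepsilon>0$. It suffices to bound the number of common zeros near this ray by $13\varepsilon r+o(r)$.

**Coprimality persists in the sector.** Let $V_0\simeq\mathbb Z^n$ be the group generated by the numbers $\rho$, and put $\Lambda_0=\mathcal K[V_0]$. The ring $\mathbb C(t)\otimes_{k_1}\widehat A$ is flat over $A$. It is generated over $\mathbb C(t)[\log z]$ by the entries and inverse determinant of the summed fundamental matrix of (F2). It is therefore a graded subring of $\Lambda_0$.

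Inverting its nonzero homogeneous elements gives a ring $\bigoplus_{\gamma\in V_0}\mathcal K_0x_\gamma$, where $\mathcal K_0\subset\mathcal K$ is a field and $x_\gamma\in\mathcal K^\times e^{\gamma z}$. Extending scalars from $\mathcal K_0$ to $\mathcal K$ gives $\Lambda_0$. So $\Lambda_0$ is flat over $A$. By going-down, $\Lambda_0/(f,g)$ is zero or has dimension at most $n-2$.

**An auxiliary function.** If the quotient is zero, there are no large common zeros in the sector. Otherwise, the monomials with exponents in $\{1,\dots,N\}^n$ span a $\mathcal K$-space of dimension $O(N^{n-2})$ in the quotient. By the pigeonhole principle, $\gg\varepsilon N^{n-1}$ of these exponents have $\operatorname{Im}(\gamma e^{i\varphi})$ in one interval of length $\varepsilon$.

For large $N$ these monomials are linearly dependent in the quotient. Dividing a relation by one of them, we obtain
$$0\ne\Psi=\sum a_\gamma e^{\gamma z}\in(f,g)\Lambda_0,\qquad|\operatorname{Im}(\gamma e^{i\varphi})|\le\varepsilon\ \text{ whenever }a_\gamma\ne0.$$
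The function $\Psi$ vanishes at all large common zeros in the sector.

**Counting.** Rotate so that $\varphi=0$. Let $m$ be the largest real part of an exponent of $\Psi$, and put $\Phi=e^{-mz}\Psi$. For large $z$ with $|\arg z|\le\pi/4$,
$$\log|\Phi(z)|\le\varepsilon|\operatorname{Im}z|+O(\log|z|).$$
Choose $0<s<1/20$ so that the numbers $\operatorname{Re}(\gamma(1+is))$ are distinct for the exponents $\gamma$ of $\Psi$. One term then dominates at $z_x=x(1+is)$, and
$$\log|\Phi(z_x)|\ge-\varepsilon sx-O(\log x).$$

Apply Jensen's formula on $|z-z_x|\le6sx$. The number of zeros of $\Phi$ in $|z-z_x|\le3sx$ is at most
$$\frac{8\varepsilon sx+O(\log x)}{\log2}\le12\varepsilon sx+O(\log x).$$
This disc contains the rectangle $x\le\operatorname{Re}z\le(1+s)x$, $|\operatorname{Im}z|\le sx$. Summing over $x=(1+s)^j\le r$ bounds the number of common zeros near the ray by $13\varepsilon r+O(\log^2r)$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎
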